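\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Sampling of non-Gaussian fields on arbitrary networks\\ in nearly linear time by subspace decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct and analyze a multigrid Monte Carlo method for random fields whose energy is a sum of uniformly convex potentials over the edges of a network. On every weighted network with $m$ edges, the method produces a sample with total variation error $\varepsilon$ in $O(\kappa m)$ operations, up to logarithmic factors, where $\kappa$ is the ratio between the upper and lower convexity bounds of the potentials. To our knowledge, such a bound was previously available only for Gaussian fields. The Markov chain moves along finite element hat functions, defined on an artificial mesh and restricted to the nodes. The mesh is placed in random coordinates computed from resolvents of the graph Laplacian. The main step is to prove that this gives a stable subspace decomposition with polylogarithmic overlap, without any assumption on the geometry of the network. On lattice boxes the standard multilevel basis can be used instead, and the entropy then decays at a rate per sweep that is independent of the size of the box.
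\end{abstract}

\section{Introduction}

Random fields with an energy that depends on differences between neighbouring values are used to model interfaces and anharmonic crystals \cite{Funaki}, and serve as priors in spatial statistics. They are usually simulated by Markov chains that update one node at a time. Such chains move long waves very slowly. For a massless field on a lattice box of side $R$, they need on the order of $R^2$ sweeps to relax. This effect is called critical slowing down, and it is the stochastic counterpart of the slow convergence of the Gauss--Seidel iteration.

Goodman and Sokal \cite{GS} introduced multigrid Monte Carlo to overcome this effect, and proved that it does so for Gaussian lattice fields. Kazashi, M\"uller and Scheichl \cite{KMS} have since given a grid-independent convergence theory for a wider class of Gaussian measures. Gaussian fields on arbitrary graphs can also be sampled in nearly linear time, using Laplacian solvers \cite{ST,CCLPT}. These results rest on the linearity of the Gaussian problem. For non-Gaussian fields, the evidence on multigrid Monte Carlo that we know of is numerical or heuristic. When the energy is uniformly convex, one can instead precondition a general log-concave sampler with the graph Laplacian. With $n$ nodes and $m$ edges, the methods of \cite{AC,FYC} then need about $m\sqrt n$ operations. We know of no general method that reaches small total variation error with polylogarithmically many gradient evaluations. Ascolani, Lavenant and Zanella \cite{ALZ} proved a dimension-free entropy contraction for the Gibbs sampler. Applied to single-node updates, however, their bound contains the condition number of the Laplacian.

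We consider measures on functions $u$ defined on the nodes of a weighted graph, of the form
\[
\nu(du)\propto \exp\Big(-\sum_{e}\Phi_e(\nabla u(e))\Big)\,du,
\qquad \alpha c_e\le \Phi_e''\le \beta c_e,
\]
where $c_e$ is the weight of the edge $e$. We ask whether multigrid moves remove critical slowing down for these measures, and whether they can be sampled in nearly linear time on every network. Theorem~\ref{thm:main} answers both questions positively, up to logarithmic factors: the cost is $O(\kappa m)$ times a polylogarithm, with $\kappa=\beta/\alpha$. Only a logarithm of the weight contrast enters, and the degrees, the expansion and the geometry of the graph do not enter at all.

The starting point is an idea of G\"ortz, Hellman and M\aa lqvist \cite{GHM}. To precondition linear systems on a spatial network, they cover the network by an artificial finite element mesh and restrict the hat functions to the nodes. They derive a stable subspace decomposition from a Poincar\'e inequality, an interpolation bound and a product rule. Their proof needs a network that is homogeneous and well connected in physical space. We follow the same plan, but replace physical space by random coordinates in which the three estimates hold for \emph{every} network. It is essential for sampling that the resulting functions have small total support, since a move along a function requires the potentials to be evaluated on all edges that it affects. A fast preconditioner alone does not provide this.

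Several other ingredients have precedents. Random test vectors are used to choose aggregates in algebraic multigrid \cite{LB}, and localized functions are built from spectral embeddings in \cite{LOT}. Our coordinates use Indyk's Cauchy sketch \cite{Indyk}. The Poincar\'e inequality takes the pointwise form of Haj\l asz \cite{Haj}. The product rule is a version of Moser's logarithmic estimate \cite{Moser}, and plays the role of the cutoff inequalities of Barlow and Bass \cite{BB}. The passage from a stable decomposition to mixing relies on \cite{ALZ}.

Section 2 fixes notation and Section 3 states the sampling problem and the results that we quote. Section 4 contains the method and the main theorem. The stability of the decomposition is proved in Section 5. Section 6 treats two examples and describes the limits of the result.

\section{Preliminary notation}

This section describes the network, its Laplacian and resolvent, and the finite element functions that will be restricted to it. The letter $C$ denotes absolute constants that may change from line to line.

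\subsection{Network}
Let $\mathcal G=(\NN,\EE)$ be a connected simple graph with $n\ge2$ nodes, $m$ edges and weights $1\le c_e\le W$. The nodes have no given positions. We orient the edges arbitrarily and write $\nabla v(e)=v(x)-v(y)$ for $e=(x,y)$. Let $\hat V=\RR^{\NN}$, and let $V$ be the quotient of $\hat V$ by the constants. After fixing a node $o$, we can identify $V$ with the functions that vanish at $o$.

\subsection{Operators and norms}
The Euclidean inner product and norm on $\hat V$ are $(\cdot,\cdot)$ and $|\cdot|$. The weighted Laplacian $L$ is defined by
\[
(Lv,v)=|v|_L^2=\sum_{e\in\EE}c_e\,\nabla v(e)^2 .
\]
Every node is joined to $o$ by a path with fewer than $n$ edges, and has fewer than $n$ neighbours. Therefore
\begin{equation}\label{eq:basic}
|v-v(o)|^2\le n^2|v|_L^2,\qquad \sum_{e\ni x}c_e\le nW\quad(x\in\NN).
\end{equation}
For $t>0$ we set
\[
\|v\|_t^2=|v|_L^2+t^{-1}|v|^2,\qquad Q_t=(I+tL)^{-1}.
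\]
The matrix $Q_t$ is symmetric. It is the inverse of an M-matrix and satisfies $Q_t1=1$, so each row $Q_t(x,\cdot)$ is a probability vector. Two nodes $x,y$ are called \emph{$t$-close} if
\[
\sum_{\xi\in\NN}|Q_t(x,\xi)-Q_t(y,\xi)|\le1 .
\]

\subsection{Finite element mesh and function space}
The mesh will be placed in a space $\RR^k$ of growing dimension. We use simplices, because a simplex has only $k+1$ vertices while a cube has $2^k$. Fix a mesh size $0<H\le1$ and let $\mathbf 1=(1,\dots,1)$. For $a\in\RR^k$ and $z\in\ZZ^k$ define
\[
\Lambda_z(a)=\text{the length of }\{s\in[0,1):\lfloor a/H+s\mathbf 1\rfloor=z\},
\]
with the floor taken componentwise. These are the piecewise affine hat functions on the Kuhn triangulation. For $k=0$ there is a single such function, equal to one.

\begin{lemma}\label{lem:hat}
The functions $\Lambda_z$ have the following properties.
\begin{enumerate}
\item They are nonnegative and sum to one, and at most $k+1$ of them are nonzero at any point.
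\item If $\Lambda_z(a)>0$ and $\Lambda_z(b)>0$, then $\|a-b\|_\infty<2H$.
\item $\sum_z|\Lambda_z(a)-\Lambda_z(b)|\le 2H^{-1}\sum_{i=1}^k\min(1,|a_i-b_i|)$.
\item If a prime denotes deletion of a fixed set of coordinates, then $\Lambda_\zeta(a')=\sum_{z:\,z'=\zeta}\Lambda_z(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $s$ runs through $[0,1)$, each component of the floor jumps at most once. This gives 1. If $\Lambda_z(a)>0$, then $|a_i/H-z_i|<1$ for all $i$, which gives 2. The $i$th components of the floors for $a$ and $b$ differ on a set of $s$ of length at most $\min(1,|a_i-b_i|/H)$. The left hand side of 3 is at most twice the length of the union of these sets. Finally, deleting coordinates commutes with taking the floor, which gives 4.
\end{proof}

\section{Problem formulation and assumptions}

The energy of a field $u\in V$ and the associated Gibbs measure are
\[
U(u)=\sum_{e\in\EE}\Phi_e(\nabla u(e)),\qquad \nu(du)=Z^{-1}e^{-U(u)}\,du .
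\]
Given $0<\varepsilon<1$, the task is to generate a random field whose law is within total variation distance $\varepsilon$ of $\nu$.

\subsection{Assumptions on the energy}

\begin{assumption}\label{ass:U}
The potentials $\Phi_e$ belong to $C^2(\RR)$, and we are given
\begin{enumerate}
\item constants $0<\alpha\le\beta$ with $\alpha c_e\le\Phi_e''\le\beta c_e$ for all $e\in\EE$,
\item a number $\Delta\ge U(0)-U_*$, where $U_*=\min U$.
\end{enumerate}
\end{assumption}
We write $\kappa=\beta/\alpha$. The first assumption implies
\begin{equation}\label{eq:hess}
\alpha|v|_L^2\le U''(u)[v,v]\le\beta|v|_L^2\qquad(u,v\in V).
\end{equation}
Only the logarithm of $1+\Delta$ will affect the cost, and we can take $\Delta=0$ for even potentials.

\begin{example}[Boundary values and observations]
Dirichlet conditions are imposed by merging the boundary nodes into $o$ and shifting the arguments of the adjacent potentials. A uniformly convex term that depends on one value $u(x)$ is represented by an edge from $x$ to $o$. Parallel edges are merged by adding their potentials and their weights. The model therefore includes posterior distributions with a gradient prior and noisy observations at some of the nodes.
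\end{example}

\subsection{Computational model and quoted results}
We count operations in exact real arithmetic. An elementary function, a floor, a standard random variable, and a value of $\Phi_e$ or $\Phi_e'$ each have unit cost. The relative entropy is $D(\mu\|\nu)=\int\log(d\mu/d\nu)\,d\mu$. Two results are used without proof.

\begin{theorem}[Spielman and Teng \cite{ST}]\label{thm:ST}
Let $A$ be a positive definite, symmetric, diagonally dominant matrix with $N\ge2$ nonzero entries, and let $0<\epsilon\le1/2$. Given $b$, a vector $x$ with $|x-A^{-1}b|_A\le\epsilon|A^{-1}b|_A$ can be computed in expected time $O(N\log^{C}N\,\log(1/\epsilon))$, where $|x|_A^2=(Ax,x)$.
\end{theorem}

\begin{theorem}[Ascolani, Lavenant and Zanella \cite{ALZ}]\label{thm:ALZ}
Let $\tilde\nu\propto e^{-\tilde U}$ be a probability measure on $\RR^p$, where $\tilde U\in C^2$ has a Hessian with all eigenvalues in $[\lambda,\lambda']$ and $\lambda>0$. Every probability measure $\tilde\mu$ on $\RR^p$ satisfies
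\[
\frac1p\sum_{i=1}^pD(\tilde\mu_{-i}\|\tilde\nu_{-i})\le\Big(1-\frac{\lambda}{\lambda'p}\Big)D(\tilde\mu\|\tilde\nu),
\]
where the subscript $-i$ denotes the marginal of all coordinates except the $i$th.
\end{theorem}

\section{A network sampler based on subspace decomposition}

We first construct a family of directions in $V$, which depends only on the weighted graph. The sampler repeatedly chooses one of these directions and resamples the field along it.

\subsection{Subspace decomposition}\label{sec:construction}
Fix a failure probability $0<\delta\le1/2$ and put $\ell=\log(nW/\delta)$. Let $t_j=2^{j-1}/(nW)$, and let $J$ be the first index with $t_J\ge n^2$. Then $t_J<2n^2$. Set
\[
\gamma=\frac{\log(1+64n^2)}{\pi},\quad H=\frac1{8+128\gamma},\quad
r=\Big\lceil4\log\frac{Jn^2}{\delta}\Big\rceil,\quad \tau=\min\Big(\frac H2,\frac1{4n^2W}\Big).
\]
Each of $J$, $r$ and $H^{-1}$ is at most $C\ell$.

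For each $j=1,\dots,J$, draw $r$ independent vectors $\eta\in\hat V$ with independent standard Cauchy entries. Each vector has a positive part $\eta^+$ and a negative part $\eta^-$, with $\eta=\eta^+-\eta^-$. These define two functions
\begin{equation}\label{eq:h}
h^\pm=1+Q_{t_j}\eta^\pm,\qquad\text{with}\quad h^\pm\ge1,\quad (I+t_jL)h^\pm\ge0 .
\end{equation}
For each such function $h$, compute an approximation $\tilde h\ge1$ with $\|\tilde h-h\|_\infty\le\tau$. We call the $2r$ functions $\log\tilde h$ the \emph{coordinates of scale $j$}. Note that $\|\log\tilde h-\log h\|_\infty\le\tau$.

Let $F_j:\NN\to\RR^{k_j}$ collect the coordinates of all the scales $j,\dots,J$. Thus $k_j\le k_1=2rJ\le C\ell^2$ and $k_{J+1}=0$. The restricted hat functions are
\[
\varphi_{j,z}(x)=\Lambda_z(F_j(x)),\qquad x\in\NN,\quad j=1,\dots,J+1,
\]
where we keep only those $z$ for which $\varphi_{j,z}$ does not vanish identically. By Lemma~\ref{lem:hat}.4 the levels are nested:
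\begin{equation}\label{eq:nested}
\varphi_{j+1,\zeta}=\sum_{z:\,z'=\zeta}\varphi_{j,z},
\end{equation}
where the prime deletes the coordinates of scale $j$.

The \emph{directions} $\psi_1,\dots,\psi_p$ are the indicator functions of the nodes together with all nonconstant $\varphi_{j,z}$, each scaled so that $|\psi_i|_L=1$. The next lemma is the main technical result.

\begin{lemma}\label{lem:stable}
The directions can be computed in expected time $O(m\ell^{C})$. Each node lies in the support of at most $C\ell^3$ of them, and
\begin{equation}\label{eq:C2}
\Big|\sum_{i=1}^pa_i\psi_i\Big|_L^2\le C_2\sum_{i=1}^pa_i^2\qquad(a\in\RR^p).
\end{equation}
With probability at least $1-\delta$, every $v\in V$ has a representation
\begin{equation}\label{eq:C1}
v=\sum_{i=1}^pa_i\psi_i\quad\text{in }V,\qquad \sum_{i=1}^pa_i^2\le C_1|v|_L^2 .
\end{equation}
Here $C_1=C\ell^8$ and $C_2=C\ell^3$.
\end{lemma}
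The proof is given in Section~\ref{sec:stability}.

\subsection{Multigrid Monte Carlo method}
One step of the Markov chain chooses $i\in\{1,\dots,p\}$ uniformly and replaces $u$ by $u+s\psi_i$, where $s\in\RR$ is drawn with density proportional to $\exp(-U(u+s\psi_i))$. This is a random scan form of the method in \cite{GS}. Let $P_i$ be the transition kernel for a fixed $i$, and let $P=p^{-1}\sum_iP_i$. Each $P_i$ preserves $\nu$, whether or not \eqref{eq:C1} holds.

The directions are linearly dependent, so Theorem~\ref{thm:ALZ} does not apply to $P$ directly. We apply it to an auxiliary measure on the coefficients.

\begin{lemma}\label{lem:entropy}
Let Assumption~\ref{ass:U} hold, and let $\psi_1,\dots,\psi_p$ be any nonzero elements of $V$ that satisfy \eqref{eq:C2} and \eqref{eq:C1} with some constants $C_1,C_2$. Then every probability measure $\mu$ on $V$ satisfies
\[
D(\mu P\|\nu)\le\Big(1-\frac1{\kappa C_1C_2\,p}\Big)D(\mu\|\nu).
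\]
\end{lemma}
\begin{proof}
We may assume that $D(\mu\|\nu)<\infty$. Define $\Psi:\RR^p\to V$ by $\Psi a=\sum_ia_i\psi_i$, and let $\Pi$ be the orthogonal projection onto $\ker\Psi$. The vector $a-\Pi a$ is the shortest preimage of $\Psi a$, so
\[
C_1^{-1}|a-\Pi a|^2\le|\Psi a|_L^2\le C_2|a-\Pi a|^2 .
\]
In particular $C_1C_2\ge1$. Put
\[
\tilde U(a)=U(\Psi a)+\frac{\alpha}{2C_1}|\Pi a|^2,\qquad\tilde\nu\propto e^{-\tilde U}.
\]
By \eqref{eq:hess}, the eigenvalues of the Hessian of $\tilde U$ lie in $[\alpha/C_1,\beta C_2]$. The measure $\tilde\nu$ is a product over $\ker\Psi$ and its orthogonal complement, so its image under $\Psi$ is $\nu$. Let $\tilde\mu$ have density $(d\mu/d\nu)(\Psi a)$ with respect to $\tilde\nu$. Then the image of $\tilde\mu$ is $\mu$, and $D(\tilde\mu\|\tilde\nu)=D(\mu\|\nu)$.

Let $\mu^{(i)}$ and $\nu^{(i)}$ be the images of $\mu$ and $\nu$ in $V/\RR\psi_i$. The measure $\mu P_i$ has image $\mu^{(i)}$, and has the same conditional laws as $\nu$ on the lines parallel to $\psi_i$. Moreover, the class of $\Psi a$ in $V/\RR\psi_i$ does not depend on $a_i$. The chain rule and the data processing inequality give
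\[
D(\mu P_i\|\nu)=D(\mu^{(i)}\|\nu^{(i)})\le D(\tilde\mu_{-i}\|\tilde\nu_{-i}).
\]
We average over $i$, use the convexity of relative entropy, and apply Theorem~\ref{thm:ALZ}.
\end{proof}

Each step can be carried out exactly by a standard rejection method, see \cite{Devroye,CGLLR}. The version that we need is proved in the appendix.

\begin{lemma}\label{lem:1d}
Let $g\in C^2(\RR)$ satisfy $\alpha\le g''\le\beta$, and let $A=g(0)-\min g$. An exact sample from the density proportional to $e^{-g}$ can be generated with an expected number $O(\log(2\kappa(1+A)))$ of arithmetic operations and evaluations of $g-g(0)$ and $g'$.
\end{lemma}

We start the chain from the law $\mu_0$ under which $u(o)=0$ and the other values are independent centred Gaussians with variance $(\beta nW)^{-1}$. By \eqref{eq:basic} and \eqref{eq:hess},
\[
\EX_{\mu_0}U\le U(0)+\frac{n-1}2,\qquad \log Z\le-U_*+\frac{n-1}2\log\frac{2\pi n^2}{\alpha}.
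\]
The differential entropy of $\mu_0$ is $\frac{n-1}2\log\frac{2\pi e}{\beta nW}$. Consequently
\begin{equation}\label{eq:D0}
D(\mu_0\|\nu)\le D_0:=\Delta+\frac n2\log(\kappa n^3W).
\end{equation}
This leads to the main result.

\begin{theorem}\label{thm:main}
Let $\mathcal G$ be any connected weighted network and let Assumption~\ref{ass:U} hold. Given $0<\varepsilon<1$, construct the directions with $\delta=\varepsilon/2$ and run the chain from $\mu_0$ for
\[
T=\big\lceil\kappa C_1C_2\,p\log(2D_0/\varepsilon^2)\big\rceil
\]
steps. The law of the resulting field is within total variation distance $\varepsilon$ of $\nu$. The expected number of operations, including the construction, is
\[
O\big(\kappa\,m\,\ell_*^{C}\big),\qquad \ell_*=\log\frac{nW\kappa(2+\Delta)}{\varepsilon}.
\]
\end{theorem}
\begin{proof}
If \eqref{eq:C1} holds, then Lemma~\ref{lem:entropy} and \eqref{eq:D0} give $D(\mu_0P^T\|\nu)\le\varepsilon^2/2$. By Pinsker's inequality the total variation error is then at most $\varepsilon/2$. The probability that \eqref{eq:C1} fails is at most $\varepsilon/2$. This proves the accuracy claim.

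To bound the cost, condition on the directions, and let $\mu$ be the law of the field before some step. Since $P$ preserves $\nu$, we have $D(\mu\|\nu)\le D_0$. Comparison with Gaussian integrals by \eqref{eq:hess} gives
\[
\EX_\nu e^{(U-U_*)/2}=\frac{\int e^{-(U-U_*)/2}\,du}{\int e^{-(U-U_*)}\,du}\le(2\kappa)^{n/2}.
\]
The inequality $\EX_\mu X\le D(\mu\|\nu)+\log\EX_\nu e^X$ therefore yields
\begin{equation}\label{eq:energy}
\EX_\mu(U-U_*)\le2D_0+n\log(2\kappa).
\end{equation}

The function $g(s)=U(u+s\psi_i)$ satisfies the hypothesis of Lemma~\ref{lem:1d}, with $A\le U(u)-U_*$. Let $m_i$ be the number of edges that meet $\supp\psi_i$. An evaluation of $g-g(0)$ or $g'$ costs $O(m_i)$ operations, and so does the update of $u$. Here we store an arbitrary representative of $u$ and subtract $u(o)$ only at the end. Lemma~\ref{lem:stable} gives $\sum_im_i\le Cm\ell^3$. The index $i$ is independent of $u$, so by \eqref{eq:energy} and Jensen's inequality a step has expected cost $O(m\ell^3\ell_*/p)$. The $T$ steps together cost $O(\kappa m\ell_*^{16})$. The construction is covered by Lemma~\ref{lem:stable}.
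\end{proof}

\section{Stability of the subspace decomposition}\label{sec:stability}

Lemma~\ref{lem:stable} follows from two estimates. The first says that a function is nearly constant on the support of each hat function. The second controls the gradients of the hat functions. Both are expressed through an auxiliary function $f$ with small norm $\|f\|_t$.

\subsection{Interpolation error bound}
We first show that the coordinates separate nodes that are not close.

\begin{lemma}\label{lem:separation}
With probability at least $1-\delta$ the following holds for all $j\le J$ and all $z$: any two nodes in $\supp\varphi_{j,z}$ are $t_j$-close.
\end{lemma}
\begin{proof}
Fix $j$ and two nodes $x,y$ that are not $t_j$-close. Write $q_x=Q_{t_j}(x,\cdot)$ and $q_y=Q_{t_j}(y,\cdot)$, and consider one Cauchy vector $\eta$ of scale $j$. The variable
\[
X=(h^+-h^-)(x)-(h^+-h^-)(y)=(q_x-q_y,\eta)
\]
is Cauchy distributed with scale $\|q_x-q_y\|_1>1$. Hence $|X|\ge1$ with probability at least $1/2$.

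The probability that some entry of $\eta$ exceeds $8n$ in modulus is at most $1/8$. Furthermore
\[
Y=\sum_\xi\big(q_x(\xi)+q_y(\xi)\big)|\eta(\xi)|\,1_{\{|\eta(\xi)|\le8n\}}
\]
has mean $2\gamma$, so $Y>16\gamma$ with probability at most $1/8$. Thus, with probability at least $1/4$, we have $|X|\ge1$ and all four values $h^\pm(x),h^\pm(y)$ lie in $[1,1+16\gamma]$. In this case one of $h=h^+$ and $h=h^-$ satisfies $|h(x)-h(y)|\ge1/2$, and so
\[
|\log h(x)-\log h(y)|\ge\frac1{2+32\gamma}=4H.
\]
The computed coordinate then differs at $x$ and $y$ by at least $4H-2\tau>2H$. By Lemma~\ref{lem:hat}.2, no support on level $j$ contains both nodes.

All $r$ trials fail with probability at most $(3/4)^r\le\delta/(Jn^2)$. A union bound over $j$, $x$ and $y$ completes the proof.
\end{proof}

The next lemma takes the place of a Poincar\'e inequality on patches.

\begin{lemma}\label{lem:poincare}
For every $v\in\hat V$ and $t>0$ there is a nonnegative $f\in\hat V$ with $\|f\|_t^2\le C\log(n+1)|v|_L^2$ such that
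\begin{equation}\label{eq:hajlasz}
|v(x)-v(y)|\le\sqrt2\,\big(f(x)+f(y)\big)\qquad\text{for all $t$-close }x,y.
\end{equation}
\end{lemma}
\begin{proof}
Let $w$ and $\sigma^2$ be the mean and the variance of $v$ under the rows of $Q_t$, that is,
\[
w=Q_tv,\qquad\sigma^2=Q_t(v^2)-w^2,
\]
with squares taken nodewise. Let $b=n^{-1}\sum_x\sigma^2(x)$, and define
\[
f(x)=|v(x)-w(x)|+S(x)^{1/2},\qquad S=\sigma^2+b .
\]
If $x,y$ are $t$-close, the measure $\omega=\min(Q_t(x,\cdot),Q_t(y,\cdot))$ has mass at least $1/2$. The triangle inequality in $L^2(\omega)$ gives
\[
2^{-1/2}|w(x)-w(y)|\le\|v-w(x)\|_{L^2(\omega)}+\|v-w(y)\|_{L^2(\omega)}\le\sigma(x)+\sigma(y).
\]
This proves \eqref{eq:hajlasz}.

It remains to bound $\|f\|_t$. Let $v_\lambda$ be the coefficients of $v$ in an orthonormal eigenbasis of $L$, where $\lambda$ runs over the eigenvalues with multiplicity. Then
\[
\|v-w\|_t^2=\sum_\lambda\lambda\,\frac{t\lambda}{1+t\lambda}\,v_\lambda^2\le|v|_L^2,
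\]
and taking nodewise absolute values does not increase this norm. The columns of $Q_t$ sum to one, so
\begin{equation}\label{eq:nb}
nb=|v|^2-|w|^2=\sum_\lambda\big(1-(1+t\lambda)^{-2}\big)v_\lambda^2\le2t|v|_L^2 .
\end{equation}
Hence $t^{-1}|S^{1/2}|^2=2nb/t\le4|v|_L^2$.

If $b=0$, then $S=0$ and we are done. Otherwise $b\le S\le(n+1)b$. Put $\Gamma(x)=\sum_{e\ni x}c_e\nabla w(e)^2$. From $L(w^2)=2wLw-\Gamma$ and $tLw=v-w$ we obtain
\[
G:=(I+tL)\sigma^2=v^2-w^2-2w(v-w)+t\Gamma=(v-w)^2+t\Gamma\ge0 .
\]
Since $L1=0$, the entries of $G$ sum to $nb$. For $A,B>0$, the Cauchy--Schwarz inequality applied to $\int_B^As^{-1/2}ds$ gives $(\sqrt A-\sqrt B)^2\le\frac14(A-B)(\log A-\log B)$. Using this on every edge, and then \eqref{eq:nb}, we get
\[
|S^{1/2}|_L^2\le\frac14\big(LS,\log(S/b)\big)=\frac1{4t}\big(G-\sigma^2,\log(S/b)\big)
\le\frac{nb\log(n+1)}{4t}\le\frac{\log(n+1)}2|v|_L^2 .
\]
The triangle inequality for $\|\cdot\|_t$ now gives the bound on $f$.
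\end{proof}

Together, the two lemmas give the interpolation bound.

\begin{lemma}\label{lem:interpolation}
On the event of Lemma~\ref{lem:separation}, for every $v\in\hat V$ and $1\le j\le J+1$ there are numbers $v_{j,z}$ and a nonnegative $f_j\in\hat V$ such that
\[
|v(x)-v_{j,z}|\le3f_j(x)\quad\text{for }x\in\supp\varphi_{j,z},\qquad\|f_j\|_{t_j}^2\le C\ell|v|_L^2 .
\]
\end{lemma}
\begin{proof}
For $j\le J$ take $f_j$ from Lemma~\ref{lem:poincare} with $t=t_j$. Let $v_{j,z}$ be the value of $v$ at a node where $f_j$ is smallest on $\supp\varphi_{j,z}$. Then \eqref{eq:hajlasz} gives the claim, since $2\sqrt2\le3$. Level $J+1$ has only one hat function. There we take the number $v(o)$ and $f_{J+1}(x)=|v(x)-v(o)|$, and use \eqref{eq:basic} and $t_{J+1}\ge n^2$.
\end{proof}

\subsection{Product rule bound}
The coordinates need not change slowly along each edge. Across a bottleneck, for instance, they can jump. What we can prove is a weighted bound, which comes from the sign condition in \eqref{eq:h}. For an edge $e=(x,y)$ write $f^*(e)=\max(|f(x)|,|f(y)|)$.

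\begin{lemma}\label{lem:hardy}
If $h>0$ and $(I+tL)h\ge0$, then every $f\in\hat V$ satisfies
\[
\sum_{e\in\EE}c_e\,f^*(e)^2\min\big(1,|\nabla\log h(e)|\big)^2\le16\|f\|_t^2 .
\]
\end{lemma}
\begin{proof}
Name the endpoints of $e$ so that $\rho=h(y)/h(x)\le1$, and put $d_e=\rho f(x)-f(y)$. Expanding the products gives the discrete Picone identity
\[
\rho^{-1}d_e^2=\big(f(x)-f(y)\big)^2-\big(h(x)-h(y)\big)\Big(\frac{f(x)^2}{h(x)}-\frac{f(y)^2}{h(y)}\Big).
\]
We multiply by $c_e$, sum over the edges, and use $-Lh\le h/t$. This gives
\[
\sum_ec_ed_e^2\le|f|_L^2-(Lh,f^2/h)\le\|f\|_t^2 .
\]
Next,
\[
(1-\rho)f(x)=\big(f(x)-f(y)\big)-d_e,\qquad(1-\rho)f(y)=\rho\big(f(x)-f(y)\big)-d_e ,
\]
so $(1-\rho)^2f^*(e)^2\le2\nabla f(e)^2+2d_e^2$. The claim follows because $\min(1,|\log\rho|)\le2(1-\rho)$.
\end{proof}

\begin{lemma}\label{lem:product}
For $1\le j\le J$ and every $f\in\hat V$,
\[
\sum_{e\in\EE}c_e\,f^*(e)^2\sum_z\nabla\varphi_{j,z}(e)^2\le C\ell^6\|f\|_{t_j}^2 .
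\]
\end{lemma}
\begin{proof}
Let $F=\log\tilde h$ be a component of $F_j$. Its scale is at least $j$, so Lemma~\ref{lem:hardy} applies to $h$ with some $t\ge t_j$, and $\|f\|_t\le\|f\|_{t_j}$. The solver error gives
\[
\min(1,|\nabla F(e)|)^2\le2\min(1,|\nabla\log h(e)|)^2+8\tau^2 .
\]
By \eqref{eq:basic} we have $\sum_ec_ef^*(e)^2\le nW|f|^2$. Also $8\tau^2nW\le1/(2n^3W)\le t_j^{-1}$. Therefore
\[
\sum_ec_ef^*(e)^2\min(1,|\nabla F(e)|)^2\le33\|f\|_{t_j}^2 .
\]
By Lemma~\ref{lem:hat}.3 and the Cauchy--Schwarz inequality,
\[
\sum_z\nabla\varphi_{j,z}(e)^2\le4H^{-2}k_j\sum_{F}\min(1,|\nabla F(e)|)^2,
\]
where $F$ runs over the $k_j$ components of $F_j$. The lemma follows with the constant $132H^{-2}k_j^2\le C\ell^6$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:stable}}
\begin{proof}
We begin with the cost. There are $2rJ$ systems to solve, each with a matrix $A=I+t_jL\succeq I$. Apply Theorem~\ref{thm:ST} with $\epsilon=\tau/(2+|\eta|)$. The maximum norm of the error is bounded by its $A$-norm, which is at most $\epsilon|Q_{t_j}\eta^\pm|_A\le\epsilon|\eta|\le\tau$. Replacing $\tilde h$ by $\max(\tilde h,1)$ does not increase the error. Since $\EX\log(2+|\eta|)=O(\log n)$, the solves have expected cost $O(m\ell^C)$. At each node, the nonzero values of the hat functions and their indices are found by sorting the fractional parts of $F_j(x)/H$. A lexicographic sort of the indices groups these values by hat function. This and the normalization cost $O(m\ell^C)$.

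By Lemma~\ref{lem:hat}.1, a node lies in at most $1+J(k_1+1)\le C\ell^3$ supports. Hence at most $C\ell^3$ directions have a nonzero difference on a given edge. The Cauchy--Schwarz inequality on each edge gives \eqref{eq:C2}.

To prove \eqref{eq:C1}, assume the event of Lemma~\ref{lem:separation}. Let $v\in\hat V$, take $v_{j,z}$ and $f_j$ from Lemma~\ref{lem:interpolation}, and define
\[
\II_jv=\sum_zv_{j,z}\varphi_{j,z}.
\]
The function $\II_{J+1}v$ is constant. By \eqref{eq:nested},
\begin{equation}\label{eq:telescope}
v-\II_{J+1}v=\sum_{x\in\NN}(v-\II_1v)(x)\,1_x+\sum_{j=1}^J\sum_za_{j,z}\varphi_{j,z},
\qquad a_{j,z}=v_{j,z}-v_{j+1,z'},
\end{equation}
where $1_x$ is the indicator function of $x$.

The hat functions on level one form a nonnegative partition of unity, so $|(v-\II_1v)(x)|\le3f_1(x)$. Since $|1_x|_L^2\le nW=t_1^{-1}$, the first sum satisfies
\[
\sum_x(v-\II_1v)(x)^2|1_x|_L^2\le9t_1^{-1}|f_1|^2\le C\ell|v|_L^2 .
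\]

Now fix $j\le J$ and put $f=3(f_j+f_{j+1})$. As $t_{j+1}=2t_j$, we have $\|f\|_{t_j}^2\le C\ell|v|_L^2$. By \eqref{eq:nested}, the support of $\varphi_{j,z}$ is contained in that of $\varphi_{j+1,z'}$. Hence $|a_{j,z}|\le f(x)$ for every $x\in\supp\varphi_{j,z}$. If $\nabla\varphi_{j,z}(e)\ne0$, then an endpoint of $e$ lies in this support, and so $|a_{j,z}|\le f^*(e)$. Lemma~\ref{lem:product} gives
\[
\sum_za_{j,z}^2|\varphi_{j,z}|_L^2\le\sum_ec_ef^*(e)^2\sum_z\nabla\varphi_{j,z}(e)^2\le C\ell^7|v|_L^2 .
\]
We sum over the $J\le C\ell$ levels. Constant terms in \eqref{eq:telescope} vanish in $V$. After normalizing the remaining functions we obtain \eqref{eq:C1} with $C_1=C\ell^8$.
\end{proof}

\section{Examples}

We first consider lattices, where the decomposition constants contain no logarithms. We then relax the upper bound on the second derivatives of the potentials.

\subsection{Lattice boxes}
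Consider the box $\{0,\dots,2^K\}^d$, $d\in\{2,3\}$, with unit weights and Dirichlet boundary conditions. The energy $|v|_L^2$ equals the Dirichlet integral of the piecewise affine interpolant of $v$ on the Kuhn triangulation. As directions, take the normalized interior hat functions on all the dyadic coarsenings of this triangulation, including the finest one. There are $p=O(n)$ of them, and each node lies in $O(\log n)$ supports. The multilevel norm equivalence \cite{Oswald,BY} states that these functions satisfy \eqref{eq:C2} and \eqref{eq:C1} with constants that depend only on $d$.

Call $p$ steps a sweep. Lemma~\ref{lem:entropy} gives
\[
D(\mu P^p\|\nu)\le e^{-c_d/\kappa}D(\mu\|\nu),
\]
with $c_d>0$ independent of the size of the box. A sweep makes $O(n\log n)$ edge visits on average, and Lemma~\ref{lem:1d} adds a logarithmic factor to the cost. Measured in sweeps, critical slowing down is therefore absent for all potentials that satisfy Assumption~\ref{ass:U}.

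\subsection{Anharmonic crystals}
Let the network be arbitrary again. Suppose that the potentials are even and of class $C^2$, and that for a fixed $q\ge0$
\[
\alpha c_e\le\Phi_e''(s)\le\beta c_e(1+\alpha c_es^2)^q .
\]
This includes the quartic potential $s^2/2+s^4/4$. Put $R^2=2\log(8m/\varepsilon)$ and $s_e=R(\alpha c_e)^{-1/2}$. Outside $[-s_e,s_e]$, replace $\Phi_e$ by its second order Taylor polynomial at the nearer endpoint; we assume that $\Phi_e''(s_e)$ can be evaluated. The new potentials satisfy Assumption~\ref{ass:U} with $\beta(1+R^2)^q$ in place of $\beta$, and with $\Delta=0$. Let $\nu'$ be their Gibbs measure.

Both energies have Hessian at least $\alpha L$. Under such a measure, a function that is $1$-Lipschitz for $|\cdot|_L$ deviates from its mean by more than $R/\sqrt\alpha$ with probability at most $2e^{-R^2/2}$, see \cite{Ledoux}. The function $\sqrt{c_e}\,\nabla u(e)$ is $1$-Lipschitz, and its mean is zero by symmetry. Thus the event that $|\nabla u(e)|\le s_e$ for all $e$ has probability at least $1-\varepsilon/4$ under both $\nu$ and $\nu'$. Conditioned on this event the two measures agree, so their total variation distance is at most $\varepsilon/2$. We apply Theorem~\ref{thm:main} to $\nu'$ with accuracy $\varepsilon/2$. This samples $\nu$ to accuracy $\varepsilon$ in $O(\kappa m\ell_*^{C+q})$ expected operations.

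\begin{remark}
Uniform convexity is used in an essential way. The results say nothing about double-well potentials, compact spin models or hard constraints, and we have not analyzed deterministic V- or W-cycles. The powers of the logarithms have not been optimized, and we make no claim about practical running times.
\end{remark}

\section*{Appendix}
\begin{proof}[Proof of Lemma~\ref{lem:1d}]
The minimizer of $g$ lies within $|g'(0)|/\alpha$ of the origin, and $g'(0)^2\le2\beta A$. Bisection locates it to within $\sqrt\alpha/\beta$ in $O(\log(2\kappa(1+A)))$ steps. This gives a point $a$ with $|g'(a)|\le\sqrt\alpha$. The convex function $G(s)=g(a+s)-g(a)$ satisfies
\[
-\sqrt\alpha|s|+\tfrac12\alpha s^2\le G(s)\le\sqrt\alpha|s|+\tfrac12\beta s^2 .
\]
Hence $G\ge-1/2$ everywhere, $G(s)<1$ for $|s|\le1/(2\sqrt\beta)$, and $G(s)\ge1$ for $|s|\ge3/\sqrt\alpha$. Starting from $1/(2\sqrt\beta)$ and doubling $O(\log2\kappa)$ times, we find $r_+,r_->0$ with
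\[
G(\pm r_\pm)\ge1>G(\pm r_\pm/2).
\]
By convexity, $e^{-G}$ is bounded above by the function that equals $e^{1/2}$ on $[-r_-,r_+]$, $e^{-s/r_+}$ for $s>r_+$, and $e^{s/r_-}$ for $s<-r_-$. This envelope has mass $(e^{1/2}+e^{-1})(r_++r_-)$ and can be sampled in constant time. Convexity also gives $G\le1$ on $[-r_-/2,r_+/2]$, so $e^{-G}$ has mass at least $(r_++r_-)/(2e)$. Rejection sampling therefore accepts each proposal with probability at least $1/12$. Adding $a$ to the accepted value gives the required sample.
\end{proof}

\end{document}
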